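# Every inner function is a uniform limit of interpolating Blaschke products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the approximation problem of Garnett and Jones. Every inner function lies within $\varepsilon$ of an interpolating Blaschke product whose uniform separation constant is at least $\varepsilon^C$, where $C$ is absolute. Consequently every model space has a Riesz basis of reproducing kernels, and the unit ball of $H^\infty$ is the norm-closed convex hull of the interpolating Blaschke products. The proof perturbs the inner function by a small pseudocontinuable function, which is selected by a fixed point theorem.

## 1. Introduction

A Blaschke product $B$ in the unit disk $\mathbb D$, with zeros $z_n$, is *interpolating* if
$$\delta(B):=\inf_n\,(1-|z_n|^2)|B'(z_n)|>0 .$$
We allow unimodular constant factors, and finite or empty products. A finite product of interpolating Blaschke products is a *Carleson–Newman product*.

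Frostman proved that Blaschke products are uniformly dense in the inner functions. In 1981 Garnett [G, Chapter X] and Jones [J1] asked whether the interpolating ones are dense.

### Previous results

- Jones [J1] proved that *ratios* of interpolating Blaschke products are dense in the unimodular functions.
- Marshall and Stray [MS] proved that every Carleson–Newman product is a uniform limit of interpolating Blaschke products.
- Garnett and Nicolau [GN] proved that the *linear span* of the interpolating Blaschke products is dense in $H^\infty$. Øyma [O] showed that their closed convex hull contains a small ball.
- Hjelle and Nicolau [HN] proved that the *modulus* of any inner function can be approximated uniformly in $\mathbb D$ by the modulus of an interpolating Blaschke product.
- Nicolau and Suárez [NS] proved that every inner function can be joined to a Carleson–Newman product times an invertible function, by a path consisting of inner functions times invertible functions.

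The problem is recorded as open in [HN, NS, CGP, XH]. Two weaker questions are also listed as open in [NS]. The first is whether every inner $\theta$ is a limit of products $Bh$, with $B$ interpolating and $h$ invertible in $H^\infty$. The second, due to Nikolski [N], is whether there is always an interpolating $B$ with
$$\operatorname{dist}(\theta,BH^\infty)<1,\qquad \operatorname{dist}(B,\theta H^\infty)<1. \tag{1.1}$$
It arises from the problem of finding a Riesz basis of reproducing kernels in the model space $K_\theta=H^2\ominus\theta H^2$.

### New results

We answer all three questions affirmatively.

**Theorem 1.** *There is an absolute constant $C$ such that, for every inner function $\theta$ and every $0<\varepsilon\le1/2$, there is a Blaschke product $B$ with*
$$\|\theta-B\|_\infty\le\varepsilon\qquad\text{and}\qquad |B(z)|+(1-|z|^2)|B'(z)|\ge\varepsilon^C\quad(z\in\mathbb D).$$
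*In particular, $B$ is interpolating and $\delta(B)\ge\varepsilon^C$.*

The bound for $\delta(B)$ is optimal apart from the value of $C$; see Section 7.

**Corollary 2.** *For every nonconstant inner $\theta$ there is an interpolating Blaschke product $B$ satisfying (1.1), such that the normalized reproducing kernels of $K_\theta$ at the zeros of $B$ form a Riesz basis of $K_\theta$. The Riesz bounds can be taken to be absolute constants.*

**Corollary 3.** *(a) The closed unit ball of $H^\infty$ is the norm-closed convex hull of the interpolating Blaschke products.*

*(b) The products $Bh$, with $B$ interpolating and $h$ invertible in $H^\infty$, are dense in $H^\infty$.*

### The method

Dyakonov [Dy] studies functions in a model space that have a factor "not too different" from $\theta$. There, such a factorization is reflected in the regularity of the function's *partner* under the natural involution. The estimates are tested against Carleson measures on a sublevel set of $\theta$.

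We use the same involution, prescribing the partner in order to produce the factor. If $g$ is small and both $g$ and $\tilde g=\theta\bar g$ belong to $H^\infty$, then $\theta+g$ has the invertible partner $1+\tilde g$. Its inner factor is therefore uniformly close to $\theta$. This factor is a Carleson–Newman product as soon as $\theta+g$ is not very small on any large hyperbolic disk. Only a sublevel set of $\theta$ matters for this, and on that set we can prescribe $g$ freely along sparse Carleson sequences (Section 3).

The difficulty is that the points where $g$ should be prescribed depend on $g$ itself. We attach to each dyadic interval a node that can slide vertically up from the boundary. An a priori packing estimate shows that the nodes that are needed are sparse (Section 4). A fixed point theorem then chooses the nodes and $g$ simultaneously (Section 5). Together with [MS], this already solves the problem of Garnett and Jones. Section 6 replaces [MS] by a quantitative argument.

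## 2. Preliminaries

Theorem 1 is conformally invariant, so we work in the upper half-plane $\mathbb H$ and write $z=x+iy$. Let $d$ be the distance for the hyperbolic metric $|dz|/y$. Let $U(z,R)$ and $\overline U(z,R)$ be the open and closed hyperbolic disks. The letter $C$ denotes absolute constants. Put
$$\rho(z,\zeta)=\Big|\frac{z-\zeta}{z-\bar\zeta}\Big|=\tanh\frac{d(z,\zeta)}2,\qquad q(z,\zeta)=1-\rho(z,\zeta)^2=\frac{4\operatorname{Im}z\operatorname{Im}\zeta}{|z-\bar\zeta|^2}.$$
Since $q=\cosh^{-2}(d/2)$, we have
$$q(z,\zeta)\le e^{d(z,z')}q(z',\zeta). \tag{2.1}$$
Since $1-s\le\log(1/s)\le(1-s)/s$ and $\tanh^21>1/2$, we also have
$$\log\frac1\rho\ge\frac q2\quad\text{always},\qquad \log\frac1\rho\le q\quad\text{when }d\ge2. \tag{2.2}$$
We often use the inequality $|1-\prod a_k|\le\sum|1-a_k|$, valid when all $|a_k|\le1$.

For a Blaschke product $B$ put
$$\mathcal C(B)=\sup_{z\in\mathbb H}\ \sum_{B(\zeta)=0}q(z,\zeta).$$
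Zeros are always counted with multiplicity.

**Lemma 4.** *Let $B$ be inner and $0<\tau<1$. If every disk $\overline U(z,R)$ contains a point where $|B|\ge\tau$, then $B$ is a Blaschke product and $\mathcal C(B)\le2e^R\log(1/\tau)$.*

*Proof.* Given $z$, choose $z'\in\overline U(z,R)$ with $|B(z')|\ge\tau$. Let $S$ be the singular factor of $B$. Harnack's inequality gives $\log(1/|S(z)|)\le e^R\log(1/\tau)$. Thus $1/S\in H^\infty$, so $S$ is constant. By (2.1) and (2.2),
$$\sum_\zeta q(z,\zeta)\le e^R\sum_\zeta q(z',\zeta)\le 2e^R\log\frac1{|B(z')|}.\qquad\blacksquare$$

For an inner function $\theta$ define, in terms of boundary values,
$$\mathcal M_\theta=\{g\in H^\infty:\ \tilde g:=\theta\bar g\in H^\infty\}.$$
On the disk this is the star-invariant subspace $K^\infty_{z\theta}$, and $\tilde g$ is the partner of $g$ in the sense of [Dy]. The following generalization of the Frostman shift is classical.

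**Lemma 5.** *If $g\in\mathcal M_\theta$ and $\|g\|_\infty\le1/2$, then*
$$B_g=\frac{\theta+g}{1+\tilde g}$$
*is inner, $\|B_g-\theta\|_\infty\le4\|g\|_\infty$, and $|B_g|\ge|\theta+g|/2$ in $\mathbb H$.*

*Proof.* We have $\|\tilde g\|_\infty=\|g\|_\infty$, so $1/2\le|1+\tilde g|\le3/2$ in $\mathbb H$. On the real line $\theta+g=\theta\,\overline{(1+\tilde g)}$, so $B_g$ is inner. Finally, $B_g-\theta=(g-\theta\tilde g)/(1+\tilde g)$. $\blacksquare$

We use two classical theorems.

**Frostman's theorem** [G, Chapter II]. If $\theta$ is a nonconstant inner function, then $(\theta-a)/(1-\bar a\theta)$ is a Blaschke product for all $a\in\mathbb D$ outside a set of logarithmic capacity zero.

**The Kakutani–Fan–Glicksberg theorem** [F, Gl]. Let $X$ be a nonempty compact convex subset of a Hausdorff locally convex space. Suppose that a map assigns to each $\xi\in X$ a nonempty convex set $\Lambda(\xi)\subset X$ and has closed graph. Then $\xi\in\Lambda(\xi)$ for some $\xi$.

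## 3. Interpolation by bounded pseudocontinuable functions

Fix $\eta=e^{-50}/2$.

**Proposition 6.** *There is an absolute constant $\gamma>0$ with the following property. Let $\theta$ be inner, and let $w_n=x_n+iy_n$, $1\le n\le N$, with $y_1\ge\dots\ge y_N>0$. Suppose that for each $n$*
$$|\theta|\le\eta\quad\text{on }\overline U(w_n,4), \tag{3.1}$$
$$\sum_{k>n}q(w_n,w_k)\le\gamma. \tag{3.2}$$
*Then for any $c_1,\dots,c_N\in\mathbb C$ there is $g\in\mathcal M_\theta$ with $g(w_n)=c_n$ for all $n$ and $\|g\|_\infty\le7\max_n|c_n|$.*

We use damping products, as in the interpolation formulas of Jones [J2] and Vinogradov [V]. To stay in $\mathcal M_\theta$, we build them from disjoint sets of zeros of a Frostman shift of $\theta$.

*Proof.* By Frostman's theorem, choose $a$ with $|a|=e^{-50}$ such that
$$\Theta=\frac{\theta-a}{1-\bar a\theta}$$
is a Blaschke product. Let $Z$ be its zero set, with copies of a multiple zero regarded as distinct elements. By (3.1),
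$$e^{-51}\le|\Theta|\le e^{-49}\quad\text{on each }\overline U(w_n,4). \tag{3.3}$$

**Step 1: there are many zeros near $x_n$.** Let $Z_n=\{\zeta\in Z:|\zeta-x_n|\le32y_n\}$, and let $w_n^*=x_n+32iy_n$. Then $w_n^*\in U(w_n,4)$. This disk contains no zeros of $\Theta$, so (2.2) and (3.3) give
$$\sum_{\zeta\in Z}q(w_n,\zeta)\ge49,\qquad \sum_{\zeta\in Z}q(w_n^*,\zeta)\le102 .$$
If $\zeta\notin Z_n$, then $|w_n^*-\bar\zeta|\le2|x_n-\zeta|\le2|w_n-\bar\zeta|$, and hence $q(w_n^*,\zeta)\ge8q(w_n,\zeta)$. Therefore
$$\sum_{\zeta\in Z_n}q(w_n,\zeta)\ge49-\frac{102}8>36. \tag{3.4}$$

**Step 2: allocation of zeros.** Call a finite set $Y\subset Z_k$ a *$k$-block* if
$$8\le\sum_{\zeta\in Y}q(w_k,\zeta)\le9 .$$
For such a set put $b_Y(z)=\prod_{\zeta\in Y}(z-\zeta)/(z-\bar\zeta)$. By (2.2),
$$|b_Y(w_k)|\le e^{-4}<1/50. \tag{3.5}$$
Since $|w_k-\bar\zeta|\le33y_k$ for $\zeta\in Y$, the upper bound in the definition of a block gives $\sum_Y\operatorname{Im}\zeta\le Cy_k$.

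Let $n<k$ and $\zeta\in Y$. Then $y_k\le y_n\le|w_n-\bar\zeta|$, so
$$|w_n-\bar w_k|\le|w_n-\bar\zeta|+33y_k\le34|w_n-\bar\zeta| .$$
It follows that, for an absolute constant $C_1\ge1$,
$$1-|b_Y(w_n)|^2\le\sum_{\zeta\in Y}q(w_n,\zeta)\le C_1q(w_n,w_k), \tag{3.6}$$
$$|1-b_Y(w_n)|^2\le\Big(\sum_{\zeta\in Y}\frac{2\operatorname{Im}\zeta}{|w_n-\bar\zeta|}\Big)^2\le\frac{Cy_k^2}{|w_n-\bar w_k|^2}\le C_1q(w_n,w_k). \tag{3.7}$$
Set $\gamma=1/(150C_1)$.

For $n=N,N-1,\dots,1$ we now choose three $n$-blocks, in such a way that all $3N$ blocks are disjoint. At stage $n$, the zeros already used contribute at most $3C_1\gamma<1$ to the sum (3.4), by (3.2) and (3.6). The unused zeros in $Z_n$ thus contribute more than $35$, and each contributes at most $1$. So three disjoint $n$-blocks can be selected from them. Denote the corresponding products by $b_{n,1},b_{n,2},b_{n,3}$.

**Step 3: damping.** Define
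$$\alpha_n=\frac{1+b_{n,1}}2\cdot\frac{1+b_{n,2}}2\cdot b_{n,3},\qquad \beta_n=\frac{1-b_{n,1}}2\cdot\frac{1-b_{n,2}}2,\qquad h_n=\beta_n\prod_{k>n}\alpha_k .$$
The blocks are disjoint, so expanding the products expresses $h_n$ as a linear combination of inner divisors of $\Theta$. Hence $h_n\in\mathcal M_\Theta$.

The identity
$$\Big|\frac{1+b}2\Big|^2+\Big|\frac{1-b}2\Big|^2=1-\frac{1-|b|^2}2 \tag{3.8}$$
and the Cauchy–Schwarz inequality give $|\alpha_n|+|\beta_n|\le1$ in $\mathbb H$. Put $\Pi_n=\prod_{k>n}|\alpha_k|$ for $0\le n\le N$, so that $\Pi_N=1$. Then
$$|h_n|\le\Pi_n-\Pi_{n-1},\qquad\text{and hence}\qquad\sum_n|h_n|\le1\quad\text{in }\mathbb H. \tag{3.9}$$

For $k>m$, (3.6)–(3.8) give
$$1-|\alpha_k(w_m)|\le1-|\alpha_k(w_m)|^2\le3C_1q(w_m,w_k).$$
Thus $1-\Pi_m(w_m)\le3C_1\gamma=1/50$. Using (3.5) and (3.9), we obtain
$$|h_m(w_m)|\ge\frac14\Big(\frac{49}{50}\Big)^3>0.23,$$
$$\sum_{n>m}|h_n(w_m)|\le1-\Pi_m(w_m)\le0.02,$$
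$$\sum_{n<m}|h_n(w_m)|\le\Pi_{m-1}(w_m)\le|b_{m,3}(w_m)|\le0.02 .$$
So in each row of the matrix $(h_n(w_m))_{m,n}$, the modulus of the diagonal entry exceeds the sum of the other moduli by more than $1/6$. The matrix is therefore invertible, and its inverse has norm at most $6$ on $\ell^\infty$.

Choose $h=\sum_n s_nh_n$, with $s_n\in\mathbb C$, such that $h(w_m)=c_m/(1-\bar a\theta(w_m))$ for all $m$. Put $g=(1-\bar a\theta)h$. Then $g(w_m)=c_m$, and (3.9) gives
$$\|g\|_\infty\le6\,\frac{1+|a|}{1-|a|}\max_m|c_m|\le7\max_m|c_m| .$$
Finally, $\theta\bar g=(\theta-a)\bar h=(1-\bar a\theta)\,\Theta\bar h\in H^\infty$. $\blacksquare$

## 4. Two packing lemmas

A dyadic interval is a set $I=[j2^{-k},(j+1)2^{-k})$ with $j,k\in\mathbb Z$. Let $x_I$ be its centre. The centres of distinct dyadic intervals $I,I'$ are distinct integer multiples of $\frac12\min(|I|,|I'|)$. Hence
$$|x_I-x_{I'}|\ge\tfrac12\min(|I|,|I'|)\qquad(I\ne I'). \tag{4.1}$$

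For a finite family $\mathcal F$ of dyadic intervals, let $\mathcal P(\mathcal F)$ be the compact convex set of all $t=(t_I)_{I\in\mathcal F}$ such that
$$0\le t_I\le\frac{|I|}8\quad(I\in\mathcal F),\qquad \sum_{I\in\mathcal F,\ I\subset J}t_I\le1000\,|J|\quad\text{for every dyadic }J. \tag{4.2}$$

**Lemma 7.** *There is an absolute constant $\kappa\in(0,1)$ such that, for every $\mathcal F$ and every $t\in\mathcal P(\mathcal F)$, the points*
$$w_I(t)=x_I+i\kappa t_I\qquad(t_I>0),$$
*listed in order of nonincreasing height, satisfy (3.2).*

*Proof.* Fix $I$ with $t_I>0$, and let $\mathcal S=\{I'\ne I:0<t_{I'}\le t_I\}$. For $r>0$, let $\nu(r)$ be the sum of $t_{I'}$ over those $I'\in\mathcal S$ with $|x_{I'}-x_I|\le r$. Let $s$ be the power of $2$ with $2r<s\le4r$.

The intervals counted in $\nu(r)$ that have $|I'|\le s$ lie in at most two dyadic intervals of length $s$. By (4.2), they contribute at most $8000r$. By (4.1), at most one counted interval has $|I'|\ge2s$. For that interval,
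$$t_{I'}=\min(t_I,t_{I'})\le\tfrac18\min(|I|,|I'|)\le\tfrac14|x_I-x_{I'}|\le r .$$
Thus $\nu(r)\le8001r$. With $y=\kappa t_I$, integration by parts gives
$$\sum_{I'\in\mathcal S}q\big(w_I(t),w_{I'}(t)\big)\le4\kappa\int_0^\infty\frac{y\,d\nu(r)}{r^2+y^2}\le4\kappa\cdot8001\cdot\frac\pi2 .$$
Choose $\kappa$ so that this is at most $\gamma$. $\blacksquare$

For $s>0$, let $E_I(s)$ be the closed Euclidean disk with centre $x_I+is$ and radius $s/2$. It is contained in $U(x_I+is,1)$. Write $E_I=E_I(|I|/8)$.

The next lemma is the a priori estimate. It is essential that the constant $750$ does not depend on $R$ or $\lambda$.

**Lemma 8.** *For each $R>0$ there is $K=K(R)\ge1$ with the following property. Let $F\in H^\infty$ with $\|F\|_\infty\le1$, and let $0<\lambda<1$. Let $\mathcal A$ be a family of dyadic intervals, with numbers $0<t_I\le|I|/8$ such that*
$$\max_{E_I}|F|\le\lambda^K,\qquad \max_{\overline U(x_I+it_I,\,R)}|F|\ge\lambda\qquad(I\in\mathcal A). \tag{4.3}$$
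*Then $t_I<|I|/8$ for every $I\in\mathcal A$, and*
$$\sum_{I\in\mathcal A,\ I\subset J}t_I\le750\,|J|\qquad\text{for every dyadic }J.$$

*Proof.* **Step 1: a subharmonic function that drops along each vertical segment.** We may assume that $\mathcal A$ is nonempty, so $F\not\equiv0$. The function $u=\log(1/|F|)$ is nonnegative and superharmonic. Put $\ell=\log(1/\lambda)$.

For $I\in\mathcal A$, choose $\zeta_I\in\overline U(x_I+it_I,R)$ with $u(\zeta_I)\le\ell$. By superharmonicity, the mean of $u$ over $U(\zeta_I,R+1)$ with respect to hyperbolic area $dx\,dy/y^2$ is at most $\ell$. This disk contains $E_I(t_I)$, on which $y\le3t_I/2$. So the Euclidean mean of $u$ over $E_I(t_I)$ satisfies
$$\frac4{\pi t_I^2}\int_{E_I(t_I)}u\,dx\,dy\le\frac9\pi\int_{U(\zeta_I,R+1)}u\,\frac{dx\,dy}{y^2}\le M\ell, \tag{4.4}$$
where $M\ge1$ depends only on $R$.

Set $K=3M$ and $p=1/(M\ell)$, so that $\lambda^{Kp}=e^{-3}$. Choose $\omega>0$ so small that $(\lambda^{2K}+\omega)^{p/2}\le e^{-2}$, and put
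$$v=\Big(\frac{|F|^2+\omega}{1+\omega}\Big)^{p/2}.$$
The function $v$ is smooth, and it is subharmonic because $\log v$ is. Moreover $|F|^p\le v\le1$, and $v\le e^{-2}$ on $E_I$ for $I\in\mathcal A$.

Let $A_I(s)$ be the Euclidean mean of $v$ over $E_I(s)$. By (4.4) and Jensen's inequality, $A_I(t_I)\ge e^{-1}$. Hence
$$A_I(t_I)-A_I(|I|/8)\ge e^{-1}-e^{-2}>\tfrac15. \tag{4.5}$$
In particular, $t_I<|I|/8$.

**Step 2: each drop costs energy.** The number $A_I(s)$ is the mean of $v(x_I+s\xi)$ over $|\xi-i|\le1/2$. On this disk $|\xi|\le3/2$. Differentiating and applying Cauchy–Schwarz, we get
$$s^2|A_I'(s)|^2\le\frac9\pi\int_{E_I(s)}|\nabla v|^2\,dx\,dy .$$
Let $\Gamma_I=\bigcup_{0<s\le|I|/8}E_I(s)$. A point $x+iy$ can belong to $E_I(s)$ only if $2y/3\le s\le2y$. By (4.5), Cauchy–Schwarz and Fubini's theorem,
$$\frac1{25}\le\int_{t_I}^{|I|/8}\frac{ds}{s^2}\int_{t_I}^{|I|/8}s^2|A_I'(s)|^2\,ds\le\frac{12}{\pi t_I}\int_{\Gamma_I}y|\nabla v|^2\,dx\,dy. \tag{4.6}$$

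Every point of $\Gamma_I$ satisfies $|x-x_I|\le y\le3|I|/16$. A common point of $\Gamma_I$ and $\Gamma_{I'}$ would therefore give $|x_I-x_{I'}|\le\frac38\min(|I|,|I'|)$. By (4.1), the sets $\Gamma_I$ are pairwise disjoint. Also, $\Gamma_I\subset Q_J:=J\times(0,|J|]$ whenever $I\subset J$.

**Step 3: the total energy is bounded.** The function $1-v^2$ is nonnegative and superharmonic. Its Riesz representation at $z_J=x_J+i|J|$ gives
$$\frac1{2\pi}\int_{\mathbb H}\log\frac1{\rho(z,z_J)}\,\Delta(v^2)\,dx\,dy\le1 .$$
We have $\Delta(v^2)=2v\Delta v+2|\nabla v|^2\ge2|\nabla v|^2$. On $Q_J$ we have $|z-\bar z_J|^2\le5|J|^2$, so (2.2) gives $\log(1/\rho(z,z_J))\ge2y/(5|J|)$. Therefore
$$\int_{Q_J}y|\nabla v|^2\,dx\,dy\le\frac{5\pi}2|J| .$$
Multiply (4.6) by $25t_I$ and sum over $I\subset J$. This gives $\sum t_I\le\frac{300}\pi\cdot\frac{5\pi}2|J|=750|J|$. $\blacksquare$

## 5. The fixed point argument

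Fix
$$R=4+\log(1/\kappa),\qquad K=K(R).$$
The constants have been chosen in the order $\eta,\gamma,\kappa,R,K$, and all are absolute.

**Proposition 9.** *Let $\theta$ be inner, $0<\varepsilon\le\eta/2$ and $\lambda=\varepsilon/14$. There is $g\in\mathcal M_\theta$ with $\|g\|_\infty\le\varepsilon$ such that every disk $\overline U(z,6)$ contains a point where $|\theta+g|/2\ge\lambda^K$.*

*Proof.* The statement is invariant under real translations, and $\theta$ has at most countably many zeros. So we may assume that no zero of $\theta$ has dyadic rational real part. Then $\theta/|\theta|$ is continuous on each vertical half-line $\operatorname{Re}z=x_I$.

Let
$$\mathcal G=\{g\in\mathcal M_\theta:\|g\|_\infty\le\varepsilon\},$$
with the weak-* topology of $L^\infty(\mathbb R)$. The space $H^\infty$ is weak-* closed, and $g\mapsto\theta\bar g$ is weak-* continuous. Hence $\mathcal G$ is convex, compact and metrizable. By the Poisson formula and Montel's theorem, convergence in $\mathcal G$ implies locally uniform convergence in $\mathbb H$.

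Put
$$F_g=\frac{\theta+g}2,\qquad m_I(g)=\max_{E_I}|F_g|,\qquad \Omega=\Big\{w\in\mathbb H:\max_{\overline U(w,4)}|\theta|<\eta\Big\}.$$
Then $\|F_g\|_\infty\le1$, each $m_I$ is continuous on $\mathcal G$, and $\Omega$ is open.

Fix a finite family $\mathcal F$ of dyadic intervals and write $\mathcal P=\mathcal P(\mathcal F)$. We first find $g\in\mathcal G$ such that
$$m_I(g)\ge\lambda^K\qquad\text{for all }I\in\mathcal F. \tag{5.1}$$

**Step 1: two set-valued maps.** For $t\in\mathcal P$, let $\Phi(t)$ be the set of $g\in\mathcal G$ such that
$$g(w_I(t))=2\lambda\,\frac{\theta(w_I(t))}{|\theta(w_I(t))|}\qquad\text{whenever }t_I>0\text{ and }w_I(t)\in\Omega. \tag{5.2}$$
This set is convex. The nodes in (5.2) satisfy (3.1) by the definition of $\Omega$, and they satisfy (3.2) by Lemma 7. Since $7\cdot2\lambda=\varepsilon$, Proposition 6 shows that $\Phi(t)$ is nonempty. (If there are no such nodes, $\Phi(t)=\mathcal G$.)

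The graph of $\Phi$ is closed. Indeed, let $t^j\to t$ and $g^j\to g$ with $g^j\in\Phi(t^j)$. Suppose that $t_I>0$ and $w_I(t)\in\Omega$. Both conditions are open, so they hold for $t^j$ when $j$ is large. The equation in (5.2) then passes to the limit, because $g^j\to g$ locally uniformly and $\theta(w_I(t))\ne0$.

For $g\in\mathcal G$, let $\Psi(g)$ be the set of points of $\mathcal P$ at which the linear function
$$t\longmapsto\sum_{I\in\mathcal F}t_I\big(\lambda^K-m_I(g)\big) \tag{5.3}$$
attains its maximum over $\mathcal P$. This set is nonempty and convex. The graph of $\Psi$ is closed because (5.3) is jointly continuous in $(t,g)$.

Apply the Kakutani–Fan–Glicksberg theorem to the map $(t,g)\mapsto\Psi(g)\times\Phi(t)$ on $\mathcal P\times\mathcal G$. We obtain a pair $(t,g)$ with
$$t\in\Psi(g),\qquad g\in\Phi(t).$$

**Step 2: the upper constraints in (4.2) are not attained.** Let $\mathcal A=\{I\in\mathcal F:t_I>0\}$. We check (4.3) for $F=F_g$. Fix $I\in\mathcal A$ and write $w=w_I(t)$.

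First, $m_I(g)\le\lambda^K$. Otherwise, replacing $t_I$ by $0$ would keep $t$ in $\mathcal P$ and strictly increase (5.3).

Second, if $w\in\Omega$, then (5.2) gives
$$|F_g(w)|=\tfrac12\big(|\theta(w)|+2\lambda\big)\ge\lambda .$$
If $w\notin\Omega$, there is $\zeta\in\overline U(w,4)$ with $|\theta(\zeta)|\ge\eta$, and then $|F_g(\zeta)|\ge(\eta-\varepsilon)/2\ge\lambda$. Since $d(w,x_I+it_I)=\log(1/\kappa)$, in both cases $|F_g|\ge\lambda$ at some point of $\overline U(x_I+it_I,R)$.

Lemma 8 now gives
$$t_I<\frac{|I|}8\quad(I\in\mathcal F),\qquad \sum_{I\in\mathcal F,\ I\subset J}t_I\le750|J|\quad\text{for every dyadic }J. \tag{5.4}$$

**Step 3: proof of (5.1).** Suppose that $m_I(g)<\lambda^K$ for some $I\in\mathcal F$. Replace the single coordinate $t_I$ by $|I|/8$. The sum over a dyadic interval $J$ changes only if $J\supset I$, and then it increases by at most $|J|/8$. By (5.4), the new point belongs to $\mathcal P$ and gives a strictly larger value of (5.3). This contradicts $t\in\Psi(g)$, and (5.1) follows.

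**Step 4: all dyadic intervals.** We have shown that the closed sets $\{g\in\mathcal G:m_I(g)\ge\lambda^K\}$ have the finite intersection property. By compactness, some $g\in\mathcal G$ belongs to all of them.

Given $z=x+iy$, take the dyadic interval $I\ni x$ with $y\le|I|/8<2y$. Moving first vertically and then horizontally, we see that $d(z,x_I+i|I|/8)\le\log2+4$. Hence $E_I\subset U(z,6)$, and the proposition follows. $\blacksquare$

By Lemmas 4 and 5, the function $B_g$ is a Blaschke product with
$$\|B_g-\theta\|_\infty\le4\varepsilon,\qquad \mathcal C(B_g)\le C\log(1/\varepsilon).$$
Finiteness of $\mathcal C(B)$ is the standard characterization of Carleson–Newman products. So the density of interpolating Blaschke products follows at this point from [MS]. The next section proves the quantitative statement without using either of these two facts.

## 6. Proof of Theorem 1

For $f\in H^\infty$ put
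$$Df(z)=2y|f'(z)|,\qquad Tf=|f|+Df .$$
On the disk, $Df$ corresponds to $(1-|z|^2)|f'(z)|$. The Schwarz–Pick lemma gives $Df\le1-|f|^2$ when $\|f\|_\infty\le1$. In particular,
$$|Tf_1-Tf_2|\le2\|f_1-f_2\|_\infty. \tag{6.1}$$

As in [MS], we apply Frostman shifts to subproducts. We treat a bounded number of separated families of disks one after another, as in Donaldson's quantitative transversality argument [Do].

**Lemma 10.** *There is an absolute constant $C_2\ge1$ with the following property. Let $B$ be a Blaschke product with $\mathcal C(B)\le L$, where $L\ge1$, and let $0<\sigma\le e^{-2L}$. Let $z_j$ be points with $d(z_j,z_k)\ge6$ for $j\ne k$. Then there is an inner function $B^*$ with $\|B^*-B\|_\infty\le\sigma$ and $TB^*\ge\sigma^{C_2}$ on $\bigcup_jU(z_j,1)$.*

*Proof.* The disks $U(z_j,3)$ are disjoint. Let $b_j$ be the finite Blaschke product formed from the zeros of $B$ in $U(z_j,3)$. By (2.1), its degree is at most $n:=\lceil e^3L\rceil$. By (2.2),
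$$|B/b_j|\ge e^{-L}\ge2\sigma\qquad\text{on }U(z_j,1). \tag{6.2}$$
Call $j$ *occupied* if $b_j$ is nonconstant.

**Step 1: sparse classes.** By (2.1), for every $j$, every $k$ and every $z\in U(z_j,1)$,
$$\sum_{l\text{ occupied}}q(z_j,z_l)\le e^3L\le n,\qquad 1-|b_k(z)|^2\le ne^4q(z_j,z_k).$$
Let $N=\lceil100e^4n^2\rceil$. We claim that the occupied indices can be split into $N$ classes so that, for each occupied $j$, the sum of $q(z_j,z_k)$ over the other members $k$ of its class is at most $n/N$.

For finitely many indices, take a partition that minimizes the total of $q(z_j,z_k)$ over pairs in a common class. If some $j$ violated the claim, moving it to the class with which it interacts least would decrease that total. The infinite case follows by a diagonal argument.

Thus, summing over the other members of the class of $j$,
$$\sum_{k}\big(1-|b_k(z)|^2\big)\le\frac1{100}\qquad(z\in U(z_j,1)). \tag{6.3}$$

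**Step 2: avoiding critical values.** Put $r_i=16^{-i}\sigma/N$ for $1\le i\le n$. The annuli $\{r_i/4<|w|<4r_i\}$ are disjoint subsets of $\mathbb D$. For occupied $j$, the proper map $b_j:\mathbb H\to\mathbb D$ has at most $n-1$ critical values. Choose $i(j)$ so that the corresponding annulus contains none of them, and write $r=r_{i(j)}$.

If $r/2\le|b_j(z)|\le2r$, the open disk of radius $r/4$ about $b_j(z)$ lies in that annulus. So $b_j$ has an inverse branch on this disk, with values in $\mathbb H$, that sends the centre to $z$. The Schwarz–Pick lemma gives
$$Db_j(z)\ge r/4\qquad\text{whenever }r/2\le|b_j(z)|\le2r. \tag{6.4}$$

**Step 3: the perturbation.** Subdivide each class according to the value of $i(j)$. This gives finitely many groups $S$, each with a radius $r_S$, and $\sum_Sr_S\le\sigma/15$. Let $b_S$ be the Blaschke product with the zeros of all $b_j$, $j\in S$. Write $B=P\prod_Sb_S$ with $P$ inner, and set
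$$b_S^*=\frac{b_S-r_S}{1-r_Sb_S},\qquad B^*=P\prod_Sb_S^* .$$
Then $\|B^*-B\|_\infty\le\sum_S\|b_S^*-b_S\|_\infty\le4\sum_Sr_S\le\sigma$.

**Step 4: the lower bound.** Let $z\in U(z_j,1)$. If $j$ is not occupied, (6.2) gives $|B^*(z)|\ge\sigma$.

Otherwise let $j\in S$, put $r=r_S$, and write $b_S=b_j\varphi$. By (6.3), $1-|\varphi(z)|^2\le0.01$. So $|\varphi(z)|\ge0.99$ and $D\varphi(z)\le0.01$. There are two cases.

- If $|b_j(z)|\notin[r/2,2r]$, then $|b_S(z)-r|\ge r/2$, so $|b_S^*(z)|\ge r/4$.
- If $|b_j(z)|\in[r/2,2r]$, then (6.4) gives $Db_S(z)\ge0.99\,r/4-0.02\,r\ge r/5$. Hence $Db_S^*(z)\ge\frac{1-r}{1+r}Db_S(z)\ge r/10$.

In both cases $Tb_S^*(z)\ge r/10$.

Write $B^*=b_S^*H$. Then $H$ is inner and $\|H-B/b_S\|_\infty\le\sigma$. Since $|B/b_S|\ge|B/b_j|$, (6.2) gives $|H(z)|\ge\sigma$. Also $DH\le1$. At the point $z$ we therefore have
$$TB^*\ge|B^*|+\frac\sigma2DB^*\ge\sigma|b_S^*|+\frac\sigma2\big(\sigma Db_S^*-|b_S^*|\big)\ge\frac{\sigma^2}2\,Tb_S^*\ge\frac{\sigma^3}{20N\,16^n}.$$
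Finally, $20N\,16^n\le e^{CL}\le\sigma^{-C}$. $\blacksquare$

*Proof of Theorem 1.* First let $0<\varepsilon\le\eta/2$, and put $\tau=(\varepsilon/14)^K$. By Proposition 9 and Lemma 5, there is an inner function $B_0$ with $\|B_0-\theta\|_\infty\le4\varepsilon$ such that every disk $\overline U(z,6)$ contains a point where $|B_0|\ge\tau$. By Lemma 4, every inner function $B$ with $\|B-B_0\|_\infty\le\tau/2$ is a Blaschke product satisfying
$$\mathcal C(B)\le L:=2e^6\log(2/\tau). \tag{6.5}$$

Take a maximal set of points in $\mathbb H$ with mutual distances at least $1$. The open unit hyperbolic disks about these points cover $\mathbb H$. By comparison of areas, each point has a bounded number of neighbours within distance $6$. Greedy colouring therefore splits the set into families $X_1,\dots,X_m$, each with mutual distances at least $6$, where $m$ is absolute.

Put $\sigma_1=e^{-2L}\le\tau/4$ and $\sigma_{s+1}=\sigma_s^{C_2}/8$. For $s=1,\dots,m$, apply Lemma 10 to $B_{s-1}$, $\sigma_s$ and $X_s$, and call the resulting inner function $B_s$. At each stage $\|B_s-B_0\|_\infty\le2\sigma_1\le\tau/2$. So $B_s$ is a Blaschke product satisfying (6.5), and the construction can continue.

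Let $B=B_m$. Then $\|B-B_s\|_\infty\le2\sigma_{s+1}$. By (6.1), on the unit disks about the points of $X_s$,
$$TB\ge\sigma_s^{C_2}-4\sigma_{s+1}=4\sigma_{s+1}\ge\sigma_{m+1}.$$
Now $\sigma_1=(\tau/2)^{4e^6}$, and $K$, $C_2$, $m$ are absolute. Hence $TB\ge\varepsilon^C$ throughout $\mathbb H$. Also $\|B-\theta\|_\infty\le4\varepsilon+\tau/2\le5\varepsilon$.

For an arbitrary $\varepsilon\in(0,1/2]$, apply this with $\eta\varepsilon/2$ in place of $\varepsilon$, and enlarge $C$. $\blacksquare$

## 7. Consequences and sharpness

*Proof of Corollary 2.* Return to the disk, and take $B$ from Theorem 1 with $\varepsilon=1/4$. Then (1.1) is immediate.

The orthogonal projection of $H^2$ onto $K_\theta$ is $P_\theta=I-M_\theta M_\theta^*$, where $M_\theta$ is multiplication by $\theta$. Hence
$$\|P_\theta-P_B\|\le2\|\theta-B\|_\infty\le1/2 .$$
So $P_\theta:K_B\to K_\theta$ and its adjoint $P_B:K_\theta\to K_B$ are both bounded below by $1/2$. Thus $P_\theta:K_B\to K_\theta$ is an isomorphism whose inverse has norm at most $2$.

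By the Shapiro–Shields theorem [SS, N], the normalized Cauchy kernels at the zeros $z_n$ of $B$ form a Riesz basis of $K_B$, with bounds depending only on a lower bound for $\delta(B)$. The projection $P_\theta$ sends the $n$th of these to $(1-|\theta(z_n)|^2)^{1/2}$ times the normalized reproducing kernel of $K_\theta$ at $z_n$. Since $|\theta(z_n)|\le1/4$ and $\delta(B)\ge4^{-C}$, the corollary follows. $\blacksquare$

*Proof of Corollary 3.* (a) Marshall [M] proved that the closed unit ball of $H^\infty$ is the norm-closed convex hull of all Blaschke products. Apply Theorem 1.

(b) Let $f\in H^\infty(\mathbb H)$ with $0<\|f\|_\infty\le1$. Repeat the proof of Proposition 9 with $f$ in place of $\theta$ and $H^\infty$ in place of $\mathcal M_\theta$. The only step needing comment is that $\Phi(t)$ is nonempty. For this, apply Proposition 6 to the inner function $e^{iAz}$, with $A$ so large that (3.1) holds at the finitely many nodes.

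We obtain $g$ with $\|g\|_\infty\le\varepsilon$ such that $F=(f+g)/2$ has modulus at least $\lambda^K$ somewhere in every disk $\overline U(z,6)$. The outer factor $h$ of $F$ satisfies $|F|\le|h|\le1$. Harnack's inequality, as in Lemma 4, shows that $1/h\in H^\infty$. Now apply Theorem 1 to the inner factor of $F$. $\blacksquare$

**Sharpness.** Let $\theta(z)=e^{iz}$ on $\mathbb H$, and let $B$ be a Blaschke product with $\|B-\theta\|_\infty\le\varepsilon\le1/e$. Then $B$ is nonconstant. At any zero $x+iy$ of $B$ we have $e^{-y}\le\varepsilon$, and so
$$\delta(B)\le DB(x+iy)\le2ye^{-y}+\varepsilon\le\varepsilon\Big(1+2\log\frac1\varepsilon\Big).$$
A power of $\varepsilon$ is therefore unavoidable in Theorem 1, and the exponent must be at least $1$. We have not determined the best exponent.
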